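\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{cite}
\allowdisplaybreaks[4]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ri}{{\rm i}}
\newcommand{\R}{\mathbb R}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[The Lorentzian Calder\'on problem]{The Lorentzian Calder\'on problem for almost every potential using local measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Lorentzian Calder\'on problem for the linear wave equation on a globally hyperbolic spacetime of dimension at least three. Sources and receivers lie in an arbitrarily thin neighborhood of one timelike curve. The potential is the sum of an arbitrary $C^s$ function, with $s$ large, and one realization of a microlocally isotropic Gaussian random field. With probability one, and simultaneously for all metrics, the source-to-solution map determines the manifold, the metric, and the potential in the causal diamond of the curve, up to the natural gauge. Uniqueness holds among all globally hyperbolic spacetimes and all $C^s$ potentials. No curvature bound, analyticity, or nonlinearity is needed. The proof shows by averaging over a frequency band that two crossing Gaussian beams always scatter into each other, while multiple scattering is of lower order.
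\end{abstract}

\maketitle

\section{Introduction}

Wave equations on Lorentzian manifolds describe signals in media that change with time, such as fields in general relativity and sound in moving fluids. The Lorentzian Calder\'on problem asks whether the coefficients of such an equation can be found by sending in waves and recording the response. For time-independent coefficients it is solved by the boundary control method \cite{B87,BK92}, which rests on Tataru's unique continuation theorem \cite{T95}. The method extends to coefficients that are analytic in time \cite{E07}. General time dependence is a long-standing open case.

Real media also carry fine fluctuations, which are commonly modeled by generalized microlocally isotropic Gaussian (GMIG) random fields. It was shown in \cite{LPS08,CHL19} that waves scattered by one realization of such a potential determine its strength. Li, Li, Wang, and Yang \cite{LLWY} gave the argument a simple form for polyharmonic equations: a weighted quadratic average of the first Born term over a band $[Q,2Q]$ has a deterministic limit, and all other terms are discarded together by a pathwise estimate. In these works the background is known and the goal is a statistic of the potential. Here we use the same mechanism to find an unknown background.

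Let $(M,g)$ be a smooth globally hyperbolic spacetime of dimension $n\ge3$ and signature $(-,+,\dots,+)$. Consider
\begin{equation}\label{eq:model}
\Box_gu+Vu=f\quad{\rm in}~M,\qquad \supp u\subset J^+(\supp f),
\end{equation}
where $\Box_g=\operatorname{div}_g\nabla_g$ and $V$ is a real potential. As usual, $J^\pm$ and $I^\pm$ denote the causal and chronological futures and pasts. Let $\beta:[-1,1]\to M$ be a smooth future timelike curve, and let $O$ be an open neighborhood of it. The measurement is the source-to-solution map
\[
L_{g,V}f=u|_O,\qquad f\in L^2_{\rm comp}(O).
\]
It depends only on the coefficients in $J^+(O)\cap J^-(O)$. Hence the natural region of recovery is the causal diamond
\[
D=I^+(\beta(-1))\cap I^-(\beta(1)).
\]

The direct problem is to describe $u$ for highly oscillatory $f$. The inverse problem is to determine $(D,g,V)$ from $L_{g,V}$, which is possible only up to a gauge. Let $(M',g',V')$ be a second triple containing $O$, with diamond $D'$. We call the triples \emph{gauge equivalent} if there are a diffeomorphism $\Psi:D\to D'$ and a smooth function $h>0$ on $D$, with $\Psi={\rm id}$ and $h=1$ near $\beta((-1,1))$, such that
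\begin{equation}\label{eq:gauge}
\Psi^*g'=h^{\frac4{n-2}}g,\qquad V=h^{\frac4{n-2}}\,V'\circ\Psi-h^{-1}\Box_gh .
\end{equation}
In this case $u'\mapsto h\,u'\circ\Psi$ maps solutions to solutions.

For data on a timelike boundary, geometric optics yields the lens relation and the light ray transform of the potential \cite{S89,SY18}. These are known to be invertible only in special geometries. Alexakis, Feizmohammadi, and Oksanen recovered the potential for a known metric that satisfies a curvature bound and further geometric conditions \cite{AFO22}, or that is close to the Minkowski metric \cite{AFO25}. For unknown metrics, Oksanen, Rakesh, and Salo proved rigidity of the Minkowski metric \cite{ORS24} and, recently, a semiglobal uniqueness theorem \cite{ORS26}. Examples of non-uniqueness are given in \cite{OS26}. There are two obstacles in general: (i) unique continuation fails for smooth time-dependent coefficients \cite{A83}, and (ii) a singularity that leaves $O$ need never return. For nonlinear equations, Kurylev, Lassas, and Uhlmann \cite{KLU18} overcame the second obstacle by letting waves interact, and determined the conformal class of $D$; see also \cite{FLO21,FO22}. To our knowledge, no result of this generality is available for a linear wave equation, even with generic coefficients.

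We solve the problem for every globally hyperbolic metric and almost every potential of high finite smoothness (Theorem \ref{tm:main}). There are three main contributions. First, the band averaging of \cite{LLWY} is shown to hold for all wave packets on a single event of probability one. This matters because the relevant packets depend on the unknown coefficients. Second, for a known metric, almost every $V\in C^s$ is determined in $D$ among all $C^s$ potentials. For such potentials this removes the geometric conditions of \cite{AFO22,AFO25} and uses only local data. Third, the manifold and the metric are determined as well, and no randomness is assumed of the competing triple. Our result does not contain the deterministic results cited above, since the exceptional set contains all $C^\infty$ potentials.

Several other ideas are borrowed. Reading a truncated light ray transform from the subprincipal amplitude of a Gaussian beam comes from the nonlinear theory \cite{FO22}. Broken geodesics were used as data in \cite{KLU10,L15}. The passage from earliest arrivals to the conformal structure follows \cite{KLU18}. The splitting of a rough coefficient at a frequency-dependent scale is modeled on the paradifferential calculus \cite{B81}.

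We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of the large parameters $\kappa$ and $Q$, and $O(\kappa^{-\infty})$ for decay faster than every power. The Fourier transform is $\widehat\phi(\eta)=\int e^{-\ri z\cdot\eta}\phi(z)dz$, and $\mathscr S$ is the Schwartz space on $\R^n$. A prime on a geometric object refers to $(M',g')$. After shrinking $O$, we assume that it is relatively compact.

Section \ref{sec:pre} collects facts on random fields, wave packets, and null geodesics. Section \ref{sec:direct} treats the direct problem at high frequency. Section \ref{sec:inverse} proves uniqueness for the inverse problem, and section \ref{sec:con} contains closing remarks.

\section{Preliminaries}\label{sec:pre}

This section states the assumption on the potential and fixes the analytic and geometric tools.

\subsection{GMIG random fields}

Fix an auxiliary Riemannian metric on $M$. A real, centered, compactly supported generalized Gaussian field $\rho$ is a GMIG field of order $-m$ if its covariance operator is a classical pseudo-differential operator with principal symbol $\mu(x)|\zeta|^{-m}$. The function $0\le\mu\in C_0^\infty(M)$ is its strength.

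\begin{assumption}\label{as:V}
The potential is $V=V_0+\rho$. Here $s$ is an integer, $V_0\in C^s(M)$ is deterministic, and $\rho$ is a GMIG field of order $-m$ with
\begin{equation}\label{eq:range}
2s+n<m<\frac{8s}3-\frac n2-6 .
\end{equation}
\end{assumption}

The interval \eqref{eq:range} is nonempty whenever $s>\frac{9n}4+9$. Its lower bound gives $\rho\in C^s$ almost surely. Indeed, in a chart with a cutoff $\chi$, the field $(1-\Delta)^{r/2}(\chi\rho)$ has bounded pointwise variance for $2r<m-n$. It therefore lies in $L^q_{\rm loc}$ for all $q<\infty$, and the Sobolev embedding applies (cf. \cite{CHL19}). Throughout we put
\[
\sigma:=\frac{4s}3-2,
\]
so that the upper bound in \eqref{eq:range} reads $m+\frac n2<2(\sigma-1)$.

\subsection{Wave packets}

On each manifold fix countably many charts with cutoffs $\chi$ such that the interiors of the sets $\{\chi=1\}$ form a cover. Assign to each point one chart in which $\chi=1$ near it. In a chart, write $\langle V,\phi\rangle=\int\chi V\phi\,dz$. For $p=(x,\zeta)\in\R^{2n}$ and $G\in\mathscr S$, let
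\[
T^p_\kappa G(z)=e^{\ri\kappa\zeta\cdot(z-x)}G\big(\kappa^{\frac12}(z-x)\big),\qquad\kappa\ge1.
\]
Then
\begin{equation}\label{eq:FT}
\big|\widehat{T^p_\kappa G}(\eta)\big|=\kappa^{-\frac n2}\big|\widehat G\big(\kappa^{-\frac12}(\eta-\kappa\zeta)\big)\big| .
\end{equation}

A \emph{packet} centered at a nonzero covector $p=(x,\zeta)$ is a family $\phi_\kappa=T^p_\kappa G_\kappa$, in the chart assigned to the base point $x$, with
\begin{equation}\label{eq:packet}
G_\kappa(z)=e^{\frac\ri2Hz\cdot z}\sum_{l=0}^{s-2}\kappa^{-\frac l2}P_l(z).
\end{equation}
Here the $P_l$ are polynomials and $H$ is complex symmetric with $\Im H>0$. The \emph{profile} of the packet is $P_0e^{\frac\ri2Hz\cdot z}$. A packet is $O(\kappa^{-\infty})$ away from $x$, so the choice of cutoff is immaterial. By \eqref{eq:FT}, $\|\phi_\kappa\|_{H^{-k}}\lesssim\kappa^{-k}$ for all $k\ge0$.

A covector $p_0$ is \emph{quiet} for $V$ if it has a neighborhood on which $|\langle V,T^p_\kappa G\rangle|\lesssim\kappa^{-\sigma}$, uniformly in $p$ and for $G$ in any bounded subset of $\mathscr S$. Again we use the chart assigned to the base point of $p_0$.

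\begin{lemma}\label{lm:quiet}
Let $V$ be continuous, and let $G_{p,\kappa}\to G\ne0$ in $\mathscr S$ as $(p,\kappa)\to(p_0,\infty)$. If $|\langle V,T^p_\kappa G_{p,\kappa}\rangle|\lesssim\kappa^{-\sigma}$ uniformly for $p$ near $p_0$, then $p_0$ is quiet for $V$.
\end{lemma}

\begin{proof}
The functions $U_\kappa(p)=|\langle V,T^p_\kappa G\rangle|$ are uniformly bounded on $\R^{2n}$. After a dilation, $T^p_\kappa$ is a time-frequency shift by $\kappa^{1/2}p$. The change of window inequality \cite[Lemma 11.3.3]{G01} thus gives
\[
|\langle V,T^p_\kappa\tilde G\rangle|\le\|\tilde G\|_*\,\kappa^n\int_{\R^{2n}}\big(1+\kappa^{\frac12}|p-\tilde p|\big)^{-2\sigma-2n-1}U_\kappa(\tilde p)\,d\tilde p
\]
for all $\tilde G\in\mathscr S$, where $\|\cdot\|_*$ is a continuous seminorm. Let $B$ be the ball of radius $\epsilon$ about $p_0$. Put $\omega(p)=(1+\kappa^{1/2}\operatorname{dist}(p,B))^{2\sigma}$ and $S_\kappa=\sup U_\kappa/\omega$. Then
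\begin{equation}\label{eq:window}
|\langle V,T^p_\kappa\tilde G\rangle|\le C\|\tilde G\|_*\,\omega(p)S_\kappa,
\end{equation}
with $C$ independent of $\epsilon$. For $|p-p_0|\ge2\epsilon$ we have $U_\kappa/\omega\lesssim\kappa^{-\sigma}$. For $|p-p_0|<2\epsilon$, apply \eqref{eq:window} to $G-G_{p,\kappa}$. If $\epsilon$ is small and $\kappa$ is large, this yields $U_\kappa/\omega\le C\kappa^{-\sigma}+S_\kappa/2$. Hence $S_\kappa\lesssim\kappa^{-\sigma}$, and \eqref{eq:window} on $B$ is the assertion.
\end{proof}

\subsection{Null geodesics}

For a future null vector $v$, let $\gamma_v$ be the maximal geodesic with $\dot\gamma_v(0)=v$. Its parts with $t\ge0$ and $t\le0$ are denoted by $\gamma_v^+$ and $\gamma_v^-$. Geodesics are called distinct if their images differ.

We recall some causality theory \cite{BEE,BS05}. The causal relation is closed, the chronological relation is open, and the sets
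\[
K=J^+(\overline O)\cap J^-(\overline O),\qquad D_*=J^+(\beta(-1))\cap J^-(\beta(1))
\]
are compact. There is a smooth Cauchy temporal function $\tau$. Every point has arbitrarily small causally convex neighborhoods. A causal curve from $x$ to a point of $\partial J^+(x)=J^+(x)\setminus I^+(x)$ is an unbroken achronal null geodesic. We use the following four facts.

\begin{itemize}
\item[(C1)] If a nontrivial segment $\gamma([t_0,t_1])$ of a null geodesic lies in $\partial J^+(x)$, then $x=\gamma(t)$ for some $t\le t_0$, and $\gamma$ is achronal on $[t,t_1]$.
\item[(C2)] If two distinct null geodesics share two points, then neither is achronal on a segment that properly contains the stretch between them. Every point has a neighborhood in which distinct null geodesics share at most one point. So the number of their common points in $K$ is uniformly bounded.
\item[(C3)] Short null segments are achronal. If $\gamma_v$ is achronal on $[0,t_1]$ and $t_0<t_1$, then $\gamma_w$ is achronal on $[0,t_0]$ for all null $w$ near $v$ in $TM$.
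\item[(C4)] Suppose that $M$ and $M'$ share $O$. Null vectors based in a sufficiently small neighborhood of a point of $O$ lie on one geodesic of $M$ if and only if they lie on one geodesic of $M'$. The connecting segment then lies in $O$.
\end{itemize}
The second assertion of (C3) is the lower semicontinuity of the null cut function \cite[Theorem 9.33]{BEE}. The other assertions follow from the preceding paragraph, using causally convex sets contained in convex normal neighborhoods or in $O$.

Extend $\beta$ slightly. Fix an open tube $Z\subset O$ around $\beta([-1,1])$ that is foliated by timelike curves, one of which is $\beta$. We choose it so that each leaf starts in the past of $\beta(-1)$ and ends in the future of $\beta(1)$, these relations being realized by timelike curves in $O$.

A future null vector $a$ is \emph{outgoing} if there are $0<t_0<t_1$ such that $\gamma_a(t_0)\in Z$ and $\gamma_a$ is achronal on $[0,t_1]$. It is \emph{incoming} if the same holds with $-t_0$ and $[-t_1,0]$. By (C3) both conditions are open. Every $x\in D_*$ carries outgoing vectors. Indeed, if $x$ lies on $\beta$, use a short segment. Otherwise, use the geodesic from $x$ to the first point of $\beta$ in $J^+(x)$. The same applies to incoming vectors. For $x\in D$, the points $\gamma_a(\pm t_0)$ can be taken arbitrarily close to a point of $\beta((-1,1))$.

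\section{The direct problem}\label{sec:direct}

This section shows that a slowly varying potential cannot reverse the sign of the frequency. It also constructs Gaussian beams for $C^s$ potentials.

\subsection{The integral operators}

Let $E_V^\pm$ be the retarded and advanced solution operators of $\Box_g+V$, so that \eqref{eq:model} is solved by $E_V^+f$. They are transposes of each other. By the energy estimate they map $L^2_{\rm comp}$ to $H^1_{\rm loc}$, uniformly for $V$ in bounded subsets of $L^\infty$. By \cite[Theorem 6.5.3]{DH72}, $E_0^+$ maps $H^k_{\rm comp}$ to $H^{k+1}_{\rm loc}$ for every $k$. Moreover, its wave front relation contains only pairs of nonzero covectors that are equal or lie on one null bicharacteristic.

Let $\Gamma$ be the set of covectors dual to future causal vectors. Consider a family of smooth functions $f_\kappa$ supported in a fixed compact set. We call it \emph{positive of order $r$} if
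\begin{itemize}
\item[(a)] $\|f_\kappa\|_{H^k}\lesssim\kappa^{r+k}$ for all $k\in\mathbb Z$;
\item[(b)] $|\widehat{\chi f_\kappa}(\eta)|\lesssim(\kappa+|\eta|)^{-N}$ on $\mathcal C$ for all $N$, whenever $\chi$ is a cutoff in a chart and $\mathcal C$ is a closed cone with $(\supp\chi\times\mathcal C)\cap\Gamma=\emptyset$.
\end{itemize}
By (a), smoothing operators send $f_\kappa$ to $O(\kappa^{-\infty})$. Hence, as for wave front sets, (b) is equivalent to $Af_\kappa=O(\kappa^{-\infty})$ in $C^\infty$ for all pseudo-differential operators $A$ microsupported off $\Gamma$.

\begin{lemma}\label{lm:pos}
Let $q_\kappa$ be supported in a fixed compact set, with $\|q_\kappa\|_{C^k}\lesssim\kappa^{5k/6}$ for all $k\ge0$. Let $f_\kappa$ and $\tilde f_\kappa$ be positive. Then $q_\kappa f_\kappa$ is positive of the same order as $f_\kappa$, and
\[
\int f_\kappa\tilde f_\kappa\,d{\rm vol}_g=O(\kappa^{-\infty}),\qquad
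\int(E^+_{q_\kappa}f_\kappa)\tilde f_\kappa\,d{\rm vol}_g=O(\kappa^{-\infty}).
\]
\end{lemma}

\begin{proof}
For the first two assertions we may work in a small chart. Property (a) for $q_\kappa f_\kappa$ with $k\ge0$ is Leibniz' rule. For negative indices write $f_\kappa=(1-\Delta)^Nh_\kappa$. Then $q_\kappa f_\kappa$ is a combination of terms $\partial^\alpha(h_\kappa\partial^\nu q_\kappa)$ with $|\alpha|+|\nu|\le2N$. The $H^{-k}$ norm of such a term is at most
\[
C\kappa^{r-2N+\max\{|\alpha|-k,0\}+5|\nu|/6}\lesssim\kappa^{r-k}\qquad\text{if }N\ge3k .
\]

For (b), write $\widehat{\chi q_\kappa f_\kappa}(\eta)=(2\pi)^{-n}\int\widehat{q_\kappa}(\eta-\tilde\eta)\widehat{\chi f_\kappa}(\tilde\eta)d\tilde\eta$, and note that $|\widehat{q_\kappa}(\eta)|\lesssim\kappa^{5k/6}(1+|\eta|)^{-k}$ for every $k$. Let $\eta\in\mathcal C$. The integral over a slightly larger cone decays rapidly by (b). Outside that cone we have $|\eta-\tilde\eta|\gtrsim|\eta|+|\tilde\eta|$. The remaining integral is thus at most
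\[
C\kappa^{5k/6}(1+|\eta|)^{-N}\|\chi f_\kappa\|_{H^{N+n-k}}\lesssim\kappa^{r+N+n-k/6}(1+|\eta|)^{-N},
\]
and $k$ is arbitrarily large.

In a small chart, $\Gamma$ misses a closed half-space of covectors. The estimate of $\int f_\kappa\tilde f_\kappa$ now follows from Parseval's formula, which pairs $\eta$ with $-\eta$.

Next, $\chi E_0^+f_\kappa$ is positive of order $r-1$ for any cutoff $\chi$. Property (a) follows from the Sobolev mapping property. For (b), let $A$ be microsupported off $\Gamma$. Choose $B$, also microsupported off $\Gamma$, equal to the identity microlocally near $-\Gamma$ and near the microsupport of $A$. Bicharacteristics preserve the time orientation, so $A\chi E_0^+(I-B)$ is smoothing, while $Bf_\kappa=O(\kappa^{-\infty})$.

Finally, let $f^{(0)}=f_\kappa$ and $f^{(j+1)}=-q_\kappa E_0^+f^{(j)}$. Then $f^{(j)}$ is positive of order $r-j$, and
\[
E^+_{q_\kappa}f_\kappa=\sum_{j<N}E_0^+f^{(j)}+E^+_{q_\kappa}f^{(N)} .
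\]
Each term of the sum pairs with $\tilde f_\kappa$ to $O(\kappa^{-\infty})$. The last term is $O(\kappa^{r-N})$ in $L^2_{\rm loc}$, and $N$ is arbitrary.
\end{proof}

\subsection{Gaussian beams}

Near a compact future null geodesic segment $\gamma$ we use the coordinates $(t,y)\mapsto\exp_{\gamma(t)}\sum_ky_ke_k(t)$, where $\dot\gamma,e_1,\dots,e_{n-1}$ is a parallel frame. By the standard construction \cite{R82,FO22}, there is a smooth phase $\psi$, polynomial of degree $s$ in $y$, such that for small $y$
\[
\psi|_\gamma=0,\quad\nabla_g\psi|_\gamma=\dot\gamma,\quad\Im\psi\gtrsim|y|^2,\quad g(d\psi,d\psi)=O(|y|^{s+1}).
\]
Its coefficients solve ordinary differential equations in $t$. At any one point of $\gamma$ its covariant Hessian may be prescribed, provided that it annihilates $\dot\gamma$ and has positive definite imaginary part modulo $\dot\gamma$.

Give the monomial $\kappa^{-j}y^\alpha$, $j\in\mathbb Z$, the \emph{weight} $\ell=2j+|\alpha|$. Its product with $e^{\ri\kappa\psi}$ is $O(\kappa^{-\ell/2})$. Consider
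\[
u=\chi_0(y)e^{\ri\kappa\psi}b,\qquad b=\sum_{j\ge j_0}\ \sum_{0\le2j+|\alpha|\le s-2}\kappa^{-j}b_{j\alpha}(t)y^\alpha,
\]
where $j_0\in\mathbb Z$ and $\chi_0$ is a cutoff to a thin tube, equal to one near $y=0$. We have
\begin{equation}\label{eq:wkb}
e^{-\ri\kappa\psi}(\Box_g+V)(e^{\ri\kappa\psi}b)=-\kappa^2g(d\psi,d\psi)b+\ri\kappa\big(2g(d\psi,db)+b\,\Box_g\psi\big)+(\Box_g+V)b .
\end{equation}
Replace $V$ by its Taylor polynomial of degree $s-2$ in $y$. We call $u$ a \emph{beam} if the Taylor coefficient of $\kappa^{1-j}y^\alpha$ on the right side vanishes whenever $2j+|\alpha|\le s-2$. A beam is \emph{standard} if $b$ is a nonzero constant at one value of $t$.

\begin{lemma}\label{lm:beam}
Let $V,V'\in C^s$.
\begin{itemize}
\item[(i)] The values of the $b_{j\alpha}$ at any one $t$ are arbitrary and determine the beam. Coefficients of weight $\ell$ belong to $C^{s-\ell}$, and $(\Box_g+V)u=O(\kappa^{(3-s)/2})$ uniformly. For a standard beam, only $j\ge0$ occurs and $b_{00}$ has no zeros.
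\item[(ii)] Let $u$ and $u'$ be beams for $V$ and $V'$ with the same phase and the same values at $t_*$. If the coefficients of $u'$ of weight less than $\ell$ vanish at one $t$, then they vanish identically, and $u,u'$ have the same coefficients of weight less than $\ell+2$. If $u'$ is standard, the only difference of weight at most two is
\begin{equation}\label{eq:sub}
b_{10}(t)-b_{10}'(t)=\frac\ri2\,b_{00}(t)\int_{t_*}^t(V-V')(\gamma(r))\,dr .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Since $\nabla_g\psi=\partial_t+O(|y|)$, the equation with index $(j,\alpha)$ and weight $\ell$ expresses $\dot b_{j\alpha}$ linearly, with smooth coefficients, through
\begin{gather*}
b_{j\nu}\ \ (|\nu|\le|\alpha|),\qquad\dot b_{j\nu}\ \ (|\nu|<|\alpha|),\\
\partial_t^kb_{j-1,\nu}\ \ (k\le2,\ |\nu|\le|\alpha|+2-k),\qquad\partial_y^\nu V(t,0)\,b_{j-1,\alpha-\nu}.
\end{gather*}
No weight above $\ell$ occurs. The equations are therefore linear systems, solved in the order of increasing $j$ and then increasing $|\alpha|$. Coefficients below any given weight stay zero if they are zero initially.

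A coefficient that is differentiated $k$ times in this list has weight at most $\ell-k$. The last term is present only if $|\nu|\le\ell-2$. Induction gives $b_{j\alpha}\in C^{s-\ell}\subset C^2$. What remains in \eqref{eq:wkb} is $\kappa$ times terms of weight at least $s-1$, and derivatives of $\chi_0$ contribute $O(\kappa^{-\infty})$. For a standard beam, $2\dot b_{00}+b_{00}\Box_g\psi=0$ on $\gamma$. This proves (i).

The potential enters an equation only through coefficients whose weight is lower by at least two, which gives the first part of (ii). In the standard case the equations with $j=0$ do not involve $V$. The difference $\delta=b_{10}-b_{10}'$ satisfies $\ri(2\dot\delta+\delta\,\Box_g\psi)+(V-V')b_{00}=0$ and $\delta(t_*)=0$. This yields \eqref{eq:sub}.
\end{proof}

Let $\tilde u$ be obtained from $u$ by mollifying each $b_{j\alpha}$ at the scale $\kappa^{-1/2}$. We use a compactly supported kernel whose moments of orders $1,\dots,s$ vanish. Then
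\begin{equation}\label{eq:moll}
\|u-\tilde u\|_{L^\infty}+\kappa^{-1}\|d(u-\tilde u)\|_{L^\infty}\lesssim\kappa^{-s/2}.
\end{equation}
For a fixed smooth $b$ compactly supported in the tube, $e^{\ri\kappa\psi}b$ is positive. Indeed, (a) follows by integration by parts because $d\psi\ne0$. Property (b) follows from nonstationary phase \cite[Theorem 7.7.1]{H83}, because $d\psi\in\Gamma$ wherever $\Im\psi=0$. By Lemma \ref{lm:pos}, $\tilde u$ and its derivatives are positive after multiplication by a cutoff in $t$.

\section{The inverse problem}\label{sec:inverse}

We probe the medium with two beams and split the measurement into a leading term and a residual. The leading term is then used to recover the potential and the conformal structure.

\subsection{The Born approximation}

Let $v,w$ be future null vectors based in $O$, and choose $T$ with $|\tau|<T$ on $K$. Let $u_1$ be a beam along $\gamma_v$, continued into $\{\tau>T\}$. Let $u_2$ be a beam along $\gamma_w$, continued backward into $\{\tau<-T\}$. Take a smooth $\theta_1(t)$ equal to $0$ for $t\le-\epsilon$ and to $1$ for $t\ge-\epsilon/2$, and put $\theta_2(t)=\theta_1(-t)$. For small $\epsilon$ and thin tubes, the sources
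\[
f_j=[\Box_g,\theta_j]\tilde u_j,\qquad j=1,2,
\]
are positive and supported in $O$. The measurement and its leading term are
\[
F_\kappa=\int_O(L_{g,V}f_1)f_2\,d{\rm vol}_g,\qquad
B_\kappa=\int_MV\theta_1\theta_2\,\tilde u_1\tilde u_2\,d{\rm vol}_g,
\]
and $F_\kappa+B_\kappa$ is the residual. There is no complex conjugate in $F_\kappa$, so it records only waves whose frequency has changed sign.

When $\gamma_v$ and $\gamma_w$ are distinct, a \emph{crossing point} of $(v,w)$ is a point $\gamma_v(t)=\gamma_w(r)$ with $t\ge0\ge r$. The \emph{crossing covector} is the dual of the timelike vector $\dot\gamma_v(t)+\dot\gamma_w(r)$. By (C2) there are finitely many crossing points.

In the estimates below we may cut $V$ off outside a neighborhood of $K$ and of the two tubes. Mollification in charts at the scale $\kappa^{-5/6}$ then gives
\begin{equation}\label{eq:split}
V=q_\kappa+R_\kappa,\qquad\|R_\kappa\|_{L^\infty}\lesssim\kappa^{-5s/6},
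\end{equation}
with $q_\kappa$ as in Lemma \ref{lm:pos}.

\subsection{Analysis of the leading term}

\begin{lemma}\label{lm:lead}
Let $V\in C^s$, let $\gamma_v$ and $\gamma_w$ be distinct, and let $p_i=(x_i,\zeta_i)$ be the crossing covectors. For small $\epsilon$ and thin tubes the following hold.
\begin{itemize}
\item[(i)] $B_\kappa=\sum_i\langle V,\phi_{i,\kappa}\rangle+O(\kappa^{-\sigma})$. Here $\phi_{i,\kappa}$ is the packet centered at $p_i$ obtained by Taylor expansion of $u_1u_2|\det g|^{1/2}$ at $x_i$ up to weight $s-2$. For standard beams its profile is nonzero.
\item[(ii)] Let $v$, $w$, and the initial data of two standard beams depend smoothly on a parameter $\lambda$ near $0$. Then
\[
B_\kappa=\sum_i\langle V,T^{p_i(\lambda)}_\kappa G_{i,\lambda,\kappa}\rangle,
\]
where $p_i(\lambda)\to p_i$ as $\lambda\to0$ and the $G_{i,\lambda,\kappa}$ are bounded in $\mathscr S$. If the geodesics meet near $x_i$ for all $\lambda$, then $p_i(\lambda)$ is their crossing covector, and $G_{i,\lambda,\kappa}$ tends in $\mathscr S$ to the profile in (i) as $(\lambda,\kappa)\to(0,\infty)$.
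\end{itemize}
\end{lemma}

\begin{proof}
The integrand of $B_\kappa$ is supported in small neighborhoods of the $x_i$, on which $\theta_1\theta_2=1$. There the phase $\varphi=\psi_1+\psi_2$ satisfies $\varphi(x_i)=0$, $d\varphi(x_i)=\zeta_i$, and $\Im\varphi\gtrsim|z-x_i|^2$.

Substitute $z=x_i+\kappa^{-1/2}\tilde z$ and expand in powers of $\kappa^{-1/2}$ on $|\tilde z|\le\kappa^{1/10}$. Outside this set all terms are $O(\kappa^{-\infty})$. A coefficient of weight $\ell$ must be expanded to order $s-2-\ell$, which Lemma \ref{lm:beam} permits. With \eqref{eq:moll} we obtain $\tilde u_1\tilde u_2|\det g|^{1/2}=\phi_{i,\kappa}+O(\kappa^{(1-s)/2})$. The error pairs with $R_\kappa$ to $O(\kappa^{-\sigma})$. Both functions pair with $q_\kappa$ to $O(\kappa^{-\infty})$, by Lemma \ref{lm:pos} and the bound $\|\phi_{i,\kappa}\|_{H^{-k}}\lesssim\kappa^{-k}$. This proves (i).

In (ii), $\Im\varphi\ge0$ has a nondegenerate minimum at a point $x_i(\lambda)$ near $x_i$. This is the intersection point whenever there is one. The covector $p_i(\lambda)=d\varphi(x_i(\lambda))$ is real. Define $G_{i,\lambda,\kappa}$ by writing the part of $\tilde u_1\tilde u_2|\det g|^{1/2}$ near $x_i$ as $T_\kappa^{p_i(\lambda)}G_{i,\lambda,\kappa}$. We have $\Im\varphi\gtrsim|z-x_i(\lambda)|^2$, and each derivative of a mollified coefficient costs at most $\kappa^{1/2}$. Hence these functions are bounded in $\mathscr S$. In the last case of (ii) they converge locally uniformly, and therefore in $\mathscr S$.
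\end{proof}

The next theorem is the counterpart of the band averaging in \cite{LLWY}. For a sum $\Phi_\kappa$ of finitely many packets, define
\[
A_Q(V,\Phi)=\frac1Q\int_Q^{2Q}\kappa^{m+\frac n2}|\langle V,\Phi_\kappa\rangle|^2d\kappa,\qquad Q\in\mathbb N .
\]
Let $\tilde\mu(p)$ be the principal symbol of the covariance operator in the chart, with respect to Lebesgue measure. It is positive exactly when $\mu(x)>0$.

\begin{theorem}\label{tm:lead}
Let $V$ satisfy Assumption \ref{as:V}. Almost surely, for all finite sums $\Phi_\kappa$ of packets with distinct base points, centers $p_i$, and profiles $G_i$,
\begin{equation}\label{eq:erg}
\liminf_{Q\to\infty}A_Q(V,\Phi)\ \ge\ \lim_{Q\to\infty}A_Q(\rho,\Phi)=\sum_i\tilde\mu(p_i)\|G_i\|_{L^2}^2 .
\end{equation}
\end{theorem}

\begin{proof}
Fix the number of packets, their charts, and a bound for the degrees in \eqref{eq:packet}. Then $\Phi$ is described by a point of an open subset of a finite-dimensional space. By countable exhaustion it suffices to treat a compact box $\Theta$ in this set. All estimates below are uniform on $\Theta$.

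Let $c(z,\eta)$ be the full symbol of the covariance operator $\mathcal C$ of $\chi\rho$ in a chart. Direct substitution gives $\kappa^m\mathcal CT^p_\kappa G_\kappa=T^p_\kappa\tilde G_\kappa$, where
\[
\tilde G_\kappa(z)=\frac1{(2\pi)^n}\int e^{\ri z\cdot\eta}\kappa^mc\big(x+\kappa^{-\frac12}z,\kappa\zeta+\kappa^{\frac12}\eta\big)\widehat{G_\kappa}(\eta)\,d\eta .
\]
The rescaled symbol tends pointwise to $\tilde\mu(p)$. Each of its derivatives is bounded by a power of $1+|\eta|$, as one sees by treating $|\eta|\le\kappa^{1/2}|\zeta|/2$ and its complement separately. Thus $\tilde G_\kappa$ is bounded in $\mathscr S$ and tends to $\tilde\mu(p)$ times the profile.

Put $Y_\kappa=\kappa^{\frac m2+\frac n4}\langle\rho,\Phi_\kappa\rangle$, and let $\kappa_1,\kappa_2\in[Q,2Q]$. Packets with different base points contribute $O(Q^{-\infty})$ to the second moments, because the covariance kernel is smooth off the diagonal. Hence $\mathbb E|Y_\kappa|^2$, and with it $\mathbb EA_Q(\rho,\Phi)$, tends to the right side of \eqref{eq:erg}. Parseval's formula and \eqref{eq:FT} also give
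\[
|\mathbb E[Y_{\kappa_1}\overline{Y_{\kappa_2}}]|+|\mathbb E[Y_{\kappa_1}Y_{\kappa_2}]|\lesssim\big(1+Q^{-\frac12}|\kappa_1-\kappa_2|\big)^{-1}.
\]
By Wick's formula, the covariance of $|Y_{\kappa_1}|^2$ and $|Y_{\kappa_2}|^2$ is the sum of the squares of the two terms on the left. So $A_Q(\rho,\Phi)$ has variance $O(Q^{-1/2})$. For polynomials of degree two in Gaussian variables, the $L^r$ norm is at most $r-1$ times the $L^2$ norm when $r\ge2$ \cite[Theorem 5.10]{J97}. Markov's inequality gives
\[
\mathbb P\big(|A_Q(\rho,\Phi)-\mathbb EA_Q(\rho,\Phi)|\ge Q^{-\frac18}\big)=O(Q^{-\infty}).
\]
Anderson's inequality \cite[Theorem 2.8.10]{B98} states that translation does not increase the centered Gaussian measure of a closed symmetric convex set. Applied to balls in $L^2(Q,2Q)$, it yields
\[
\mathbb P\big(A_Q(V,\Phi)\le\mathbb EA_Q(\rho,\Phi)-Q^{-\frac18}\big)=O(Q^{-\infty}).
\]

As functions on $\Theta$, the quantities $A_Q(\rho,\Phi)$, $A_Q(V,\Phi)$, and $\mathbb EA_Q(\rho,\Phi)$ have Lipschitz constants at most $CQ^{m+n}$. The constant $C$ is almost surely finite and independent of $Q$. Take a net in $\Theta$ of mesh $Q^{-m-n-1}$ and of cardinality polynomial in $Q$. By the Borel--Cantelli lemma, for large $Q$ neither of the two events above occurs at any point of the net. The Lipschitz bound extends the conclusion to all of $\Theta$.
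\end{proof}

Suppose that $\mu>0$ on $D$. Since $m+\frac n2<2(\sigma-1)$, the inequality \eqref{eq:erg} implies the following property. It is all that we shall use about $V$ beyond $V\in C^s$.

\begin{itemize}
\item[(N)] Let $\Phi_\kappa$ be a finite sum of packets with distinct base points, one of which is based in $D$ and has a nonzero profile. Then $\langle V,\Phi_\kappa\rangle$ is not $O(\kappa^{1-\sigma})$.
\end{itemize}

\subsection{Analysis of the residual term}

The residual is estimated deterministically, so the estimate applies to a competing potential as well.

\begin{theorem}\label{tm:res}
For every $V\in C^s(M)$ we have $F_\kappa+B_\kappa=O(\kappa^{-\sigma})$. The estimate is locally uniform when $v$, $w$, and the initial data of the beams depend smoothly on a parameter.
\end{theorem}

\begin{proof}
The resolvent identity and \eqref{eq:split} give
\[
E_V^+=E^+_{q_\kappa}-E_V^+R_\kappa E_V^+-E_V^+R_\kappa E^+_{q_\kappa}R_\kappa E_V^+ .
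\]
By Lemma \ref{lm:pos}, the first term contributes $O(\kappa^{-\infty})$ to $F_\kappa$. Since $\|f_j\|_{L^2}\lesssim\kappa$, the third contributes $O(\kappa^{2-5s/3})$. Hence
\[
F_\kappa=-\int R_\kappa(E_V^+f_1)(E_V^-f_2)\,d{\rm vol}_g+O(\kappa^{-\sigma}).
\]
This integrand and that of $B_\kappa$ are supported in a compact subset of $\{|\tau|<T\}$. In this slab, Lemma \ref{lm:beam} and \eqref{eq:moll} show that $(\Box_g+V)(\theta_ju_j)=f_j+O(\kappa^{(3-s)/2})$. By the energy estimate, $E_V^+f_1$ and $E_V^-f_2$ differ there from $\theta_1\tilde u_1$ and $\theta_2\tilde u_2$ by $O(\kappa^{(3-s)/2})$ in $L^2$. Replacing them costs $O(\kappa^{3/2-4s/3})$. Finally, $\int q_\kappa\theta_1\theta_2\tilde u_1\tilde u_2\,d{\rm vol}_g=O(\kappa^{-\infty})$ by Lemma \ref{lm:pos}, so $R_\kappa$ may be replaced by $V$.

The argument remains valid if the parameter depends on $\kappa$ in an arbitrary way within a small compact set. This gives the uniformity.
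\end{proof}

\begin{remark}
Let $V_0=0$. Lemma \ref{lm:lead} and Theorems \ref{tm:lead} and \ref{tm:res} show that, almost surely and for all pairs of distinct geodesics,
\[
\lim_{Q\to\infty}\frac1Q\int_Q^{2Q}\kappa^{m+\frac n2}|F_\kappa|^2d\kappa=\sum_i\tilde\mu(p_i)\|G_i\|^2_{L^2},
\]
where the sum runs over the crossing covectors. Thus one realization reveals which pairs of light rays meet in $\{\mu>0\}$.
\end{remark}

\subsection{Recovery of the potential}

In this subsection and the next we work under a deterministic hypothesis.

\begin{assumption}\label{as:two}
The globally hyperbolic spacetimes $(M,g)$ and $(M',g')$ share the open set $O$, with the same metric and time orientation on it. The potentials $V$ and $V'$ are of class $C^s$, $V$ satisfies {\rm(N)}, and $L_{g,V}=L_{g',V'}$.
\end{assumption}

Applying both maps to $(\Box_g+V)\varphi$ with $\varphi\in C_0^\infty(O)$ shows that $V=V'$ on $O$. Beams for the two triples with the same initial data in $O$ therefore produce the same sources $f_j$. Theorem \ref{tm:res} then gives, locally uniformly in the parameters,
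\begin{equation}\label{eq:id}
B_\kappa=B'_\kappa+O(\kappa^{-\sigma}).
\end{equation}

\begin{theorem}\label{tm:pot}
Let Assumption \ref{as:two} hold with $(M',g')=(M,g)$. Then $V=V'$ on $D$.
\end{theorem}

\begin{proof}
Let $x\in D$ and $W=V-V'$. Choose an incoming vector $a_1$ and an outgoing vector $a_2$ at $x$ that are not proportional. Let $\gamma_{a_1}(-t_-)$ and $\gamma_{a_2}(t_+)$ be the corresponding points of $Z$, and let $v$ and $w$ be the tangent vectors there. By (C2), $x$ is the only crossing point of $(v,w)$. All of this persists under small changes of $(x,a_1,a_2)$ with $t_\pm$ fixed. Define
\[
I_1(a_1)=\int_{-t_-}^0W(\gamma_{a_1}(t))\,dt,\qquad I_2(a_2)=\int_0^{t_+}W(\gamma_{a_2}(t))\,dt .
\]

\emph{Step 1: $I_1(a_1)-I_2(a_2)$ depends only on $a=a_1+a_2$.}
In an orthonormal frame with $a=(2r,0)$, we have $a_1=r(1,\omega)$ and $a_2=r(1,-\omega)$ with $|\omega|=1$. These vectors are orthogonal for the Euclidean form $e$ of the frame, and $e$ depends only on $a$. Thus $e=e_1+e_2$, where $e_j\ge0$ has kernel $\R a_j$. Choose phases with covariant Hessians $\ri e_j$ at $x$. The Hessian $H$ of $\psi_1+\psi_2$ in the chart then depends only on $a$. So does the packet $\phi^*_\kappa=T^p_\kappa(e^{\frac\ri2Hz\cdot z})$, where $p$ is dual to $a$.

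We claim that $\phi^*_\kappa$ is a finite sum of packets that arise, as in Lemma \ref{lm:lead}(i), from pairs of beams for $V'$. Start with standard beams having suitable constant amplitudes at $x$. This matches the part of weight zero. Suppose that the discrepancy starts at weight $\ell\ge1$. The differentials of the transverse coordinates $y^{(1)},y^{(2)}$ of the two geodesics span $T_x^*M$. Modulo higher weights, the discrepancy is therefore a combination of terms
\[
\kappa^{-j_1}(y^{(1)})^{\alpha_1}\cdot\kappa^{-j_2}(y^{(2)})^{\alpha_2}
\]
of total weight $\ell$. We can distribute the power of $\kappa$ so that the first factor has weight $0$ or $1$. Both weights are then nonnegative. Beams with these monomials as their values at $x$ remove the discrepancy of weight $\ell$, and the claim follows by induction.

Now take the beams for $V$ that have the same data in $O$. By Lemma \ref{lm:beam}(ii), the correcting pairs change only in weights at least three. The change of the first pair in weight two is given by \eqref{eq:sub}. Hence the sum of the packets becomes $\phi_\kappa^*+\kappa^{-1}\phi_\kappa$, where $\phi_\kappa$ is a packet with profile
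\[
\tfrac\ri2\big(I_1(a_1)-I_2(a_2)\big)e^{\frac\ri2Hz\cdot z}.
\]
Summing \eqref{eq:id} over the pairs, we obtain
\[
\langle V,\phi_\kappa\rangle=-\kappa\langle W,\phi^*_\kappa\rangle+O(\kappa^{1-\sigma}).
\]
The first term on the right depends only on $a$. Subtract these identities for two decompositions of $a$. By (N), the two profiles agree.

\emph{Step 2: $W(x)=0$.}
The map $(a_1,a_2)\mapsto a_1+a_2$ is a submersion. So locally $I_1(a_1)-I_2(a_2)=S(a_1+a_2)$ with $S\in C^2$. Differentiating once in each variable shows that the Hessian $S''$ at $a$ vanishes on $a_1^\perp\times a_2^\perp$ for all nearby decompositions of $a$.

Rotate $\omega$ through small angles in a spatial two-plane $\Pi$ containing it, and let $\omega^\perp\in\Pi$ be its unit normal. For all these directions,
\[
S''\big((0,\omega^\perp),(0,\omega^\perp)\big)=S''\big((1,\omega),(0,\omega^\perp)\big)=S''\big((1,\omega),(1,-\omega)\big)=0 .
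\]
These identities show in turn that the spatial, mixed, and temporal components of $S''$ vanish on $\R\times\Pi$. In particular, $S''(a_1,a_1)=0$. Since $W=0$ on $O$, we have $I_1(\lambda a_1)=\lambda^{-1}I_1(a_1)$ for $\lambda$ near $1$. Differentiating twice gives $2I_1(a_1)=S''(a_1,a_1)=0$.

The same holds at nearby points of the geodesic, so $I_1(\dot\gamma_{a_1}(t))=0$ for small $|t|$. The derivative of this function at $t=0$ is $W(x)$.
\end{proof}

\subsection{Recovery of the conformal structure}

Call a pair $(v,w)$ \emph{regular} if it generates distinct geodesics both in $M$ and in $M'$. From now on, quiet means quiet for $V'$.

\begin{lemma}\label{lm:cross}
Let Assumption \ref{as:two} hold, and let $(v,w)$ be regular.
\begin{itemize}
\item[(i)] If $(v,w)$ has a crossing point in $D$, then it has a crossing covector in $M'$ that is not quiet.
\item[(ii)] If exactly one of its crossing covectors in $M'$ is not quiet, then it has a crossing point in $M$.
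\end{itemize}
\end{lemma}

\begin{proof}
Use standard beams. If all crossing covectors in $M'$ are quiet, then $B_\kappa'=O(\kappa^{-\sigma})$ by Lemma \ref{lm:lead}(i). By \eqref{eq:id} and (N), there is then no crossing point in $D$. This proves (i).

For (ii), let $p_0$ be the covector that is not quiet, and suppose that there is no crossing point in $M$. For $p$ near $p_0$, split the dual vector smoothly into two null vectors, starting from the given splitting at $p_0$. Following their geodesics in $M'$ to $O$ gives pairs $(v(p),w(p))$ near $(v,w)$. In $M$ the corresponding beams have disjoint supports, so $B_\kappa=0$. Hence $B'_\kappa=O(\kappa^{-\sigma})$ uniformly in $p$.

In the sum of Lemma \ref{lm:lead}(ii), the terms that come from quiet covectors are uniformly $O(\kappa^{-\sigma})$. So is the remaining term $\langle V',T^p_\kappa G_{p,\kappa}\rangle$. By Lemma \ref{lm:quiet}, $p_0$ is quiet, which is a contradiction.
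\end{proof}

\begin{lemma}\label{lm:future}
Let Assumption \ref{as:two} hold. For every $x\in D$ there is $x'\in D'$ such that
\begin{equation}\label{eq:future}
J^+(x)\cap Z=J'^+(x')\cap Z .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: a pencil of rays.}
Let $\mathcal A$ be a small open set of incoming vectors in the null cone at $x$, with common parameters $t_0<t_1$. We choose it so that the vectors $v(a)=\dot\gamma_a(-t_0)$ are based in $D'$ and in a neighborhood as in (C4). Let $X\subset K$ be the set of points common to all rays $\gamma^+_{v(a)}$, and define $X'\subset K'$ in the same way in $M'$. These sets grow when $\mathcal A$ shrinks, and their cardinalities are bounded by (C2). We may therefore assume that they do not change under any further shrinking. By (C2), $X\subset J^+(x)$.

For $y\in X'$, let $\xi_y(a)$ be the covector dual to the tangent of $\gamma'_{v(a)}$ at $y$. The map $\xi_y$ is continuous, and it is injective by (C4). By invariance of domain it is a homeomorphism onto an open subset of the null cone at $y$.

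Call $y$ \emph{active} if every $\xi_y(a)$ is a limit of timelike covectors at $y$ that are not quiet. If $y$ is not active, we can shrink $\mathcal A$ so that all timelike covectors at $y$ in a neighborhood of $\xi_y(\mathcal A)$ are quiet. We then call $y$ \emph{silent}. Both properties survive shrinking, so we may assume that every point of $X'$ is active or silent.

\emph{Step 2: most crossings occur in $X$ and $X'$.}
Fix a future null vector $w$ based in $O$. Let $\mathcal A_w$ consist of those $a$ for which $(v(a),w)$ is regular and has all its crossing points in $X$ and $X'$, respectively. This set is unchanged when $w$ is rescaled. It is open, because crossing points of nearby pairs are close to those of the given pair and are locally unique by (C2).

We show that it is dense. The irregular $a$ lie on at most two half-lines. Consider the set of $(a,t,r)$ for which $(v(a),w)$ is regular, $t\ge0\ge r$, and
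\begin{equation}\label{eq:meet}
\gamma_{v(a)}(t)=\gamma_w(r)\notin X .
\end{equation}
Apply the implicit function theorem to two suitable components of this equation. The set is then covered by countably many compact pieces, on each of which $(t,r)$ is the restriction of a smooth function of $a$. Suppose that the projection of one piece contains a ball in $\mathcal A$.

The quantity $g(\dot\gamma_{v(a)},\partial_a\gamma_{v(a)})$ is constant in $t$, since all the geodesics are null. It vanishes at $x$, hence identically. Differentiating \eqref{eq:meet} in $a$ and pairing with $\dot\gamma_{v(a)}$ gives
\[
g(\dot\gamma_{v(a)},\dot\gamma_w)\,dr=0 .
\]
Nonproportional null vectors are never orthogonal, so $r$ is constant on the ball. This produces a new common point, contrary to the choice of $\mathcal A$.

The same argument works in $M'$. Indeed, $g'(\dot\gamma'_{v(a)},\partial_a\gamma'_{v(a)})$ is constant in $t$ and agrees with its unprimed counterpart at $t=0$. Baire's theorem now shows that $\mathcal A_w$ is dense.

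\emph{Step 3: the first inclusion.}
Let $x\in\gamma_w^-$ and $a\in\mathcal A_w$. Apply Lemma \ref{lm:cross}(i) to $(v(a),\lambda w)$. The crossing covector at a point $y\in X'$ tends to $\xi_y(a)$ as $\lambda\downarrow0$. For small $\lambda$ it is therefore quiet if $y$ is silent. Hence $\gamma'^-_w$ contains an active point.

In particular, active points exist. They lie on one causal curve, and we let $x'$ be the earliest. Then $x'\in I'^+(\beta(-1))$, and we have shown that
\begin{equation}\label{eq:inc1}
\partial J^+(x)\cap Z\subset J'^+(x').
\end{equation}

\emph{Step 4: the second inclusion.}
Let $q\in\partial J'^+(x')\cap Z$, and assume first that $q\notin X'\setminus\{x'\}$. Choose $w$ at $q$ such that $\gamma'^-_w$ contains $x'$ and is achronal between $x'$ and $q$. By (C2), this ray contains no point of $X'$ later than $x'$. So every other point of $X'$ on it is silent.

Fix $a_0\in\mathcal A_w$ and non-quiet timelike covectors $\zeta_k\to\xi_{x'}(a_0)$ at $x'$. Let $\eta$ be dual to the tangent of $\gamma'_w$ at $x'$, and put
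\[
\lambda_k=\frac{g'(\zeta_k,\zeta_k)}{2g'(\zeta_k,\eta)} .
\]
Then $\lambda_k>0$ for large $k$, $\lambda_k\to0$, and $\zeta_k-\lambda_k\eta$ is null. Hence $\zeta_k=\xi_{x'}(a_k)+\lambda_k\eta$ with $a_k\to a_0$. For large $k$ we have $a_k\in\mathcal A_w$, and $\zeta_k$ is the only crossing covector of $(v(a_k),\lambda_kw)$ in $M'$ that is not quiet.

By Lemma \ref{lm:cross}(ii), this pair has a crossing point in $M$. That point lies in $X\subset J^+(x)$, so $q\in J^+(x)$. The finitely many excluded points $q$ are limits of earlier points on the same achronal geodesic. Therefore
\begin{equation}\label{eq:inc2}
\partial J'^+(x')\cap Z\subset J^+(x).
\end{equation}

Each leaf of $Z$ starts outside both causal futures and eventually enters $J^+(x)$. By \eqref{eq:inc1} and \eqref{eq:inc2}, it enters the two futures at the same point. This is \eqref{eq:future}. The leaf $\beta$ enters before $\beta(1)$, so $x'\in D'$.
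\end{proof}

\begin{theorem}\label{tm:conf}
Let Assumption \ref{as:two} hold. There is a conformal diffeomorphism $\Psi:D\to D'$ that is the identity on $Z\cap D$.
\end{theorem}

\begin{proof}
A point $x\in D_*$ is determined by $J^+(x)\cap Z$. Indeed, suppose that $y\in D_*$ gives the same set. By (C1), two distinct outgoing geodesics from $x$ both pass through $y$. They are achronal from the earlier of $x,y$ to a point beyond the later one, so $x=y$ by (C2). The same holds in $M'$. Thus \eqref{eq:future} defines an injective map $\Psi:x\mapsto x'$. For $x\in Z\cap D$, the same reasoning in $M'$, with two short segments from $x$, gives $\Psi(x)=x$.

The point at which a leaf of $Z$ enters $J^+(x)$ depends continuously on $x\in D_*$. This is because the causal relation is closed and the chronological relation is open. Since $D'_*$ is compact, it follows that $\Psi$ is continuous. By invariance of domain it is a homeomorphism onto an open set.

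Let $a$ be outgoing at $y\in D$, and let $w(a)=\dot\gamma_a(t_0)$ be its tangent in $Z$. By \eqref{eq:future} and (C1),
\begin{equation}\label{eq:onray}
\Psi(y)\in\gamma'_{w(a)} .
\end{equation}
Near a given $x$, choose two smooth fields of outgoing vectors that are close to each other and not proportional. By (C4), the corresponding geodesics in $M'$ are distinct. Their intersection $\Psi(y)$ is smooth in $y$ by the implicit function theorem. Exchanging the spacetimes shows that $\Psi^{-1}$ is smooth on $\Psi(D)$.

By \eqref{eq:onray}, $\Psi$ maps short pieces of outgoing geodesics into null geodesics. So $\Psi^*g'$ vanishes on an open part of each null cone of $g$. Since $n\ge3$, it is a positive multiple of $g$.

It remains to prove surjectivity. Assumption \ref{as:two} is invariant under time reversal, because $E_V^-$ is the transpose of $E_V^+$. We thus obtain a second conformal embedding $\Psi_-:D\to D'$, equal to the identity on $Z\cap D$, with $J^-(x)\cap Z=J'^-(\Psi_-(x))\cap Z$. Conformal maps preserve null geodesics. Hence $\Psi_-$ also satisfies \eqref{eq:onray} whenever $w(a)$ is based in $Z\cap D$.

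By the local uniqueness in (C2), the nonempty closed set $\{\Psi=\Psi_-\}$ is open. The diamond is connected, so $\Psi=\Psi_-$. For $0<r<1$, the preimage of $J'^+(\beta(-r))\cap J'^-(\beta(r))$ is now the compact set $J^+(\beta(-r))\cap J^-(\beta(r))$. Thus $\Psi$ is proper. Its image is open and closed in the connected set $D'$, so it is all of $D'$.
\end{proof}

\subsection{Uniqueness of the inverse problem}

We now combine these results into the main theorem.

\begin{theorem}\label{tm:main}
Let $M$ be a smooth manifold of dimension $n\ge3$, and let $V$ satisfy Assumption \ref{as:V}. Almost surely, the following holds for every smooth globally hyperbolic metric $g$ on $M$, every future timelike curve $\beta$ whose diamond $D$ lies in $\{\mu>0\}$, and every neighborhood $O$ of $\beta$.

Let $(M',g')$ be any smooth globally hyperbolic spacetime that contains $O$ with the same metric and time orientation, and let $V'\in C^s(M')$ be arbitrary. If
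\[
L_{g,V}=L_{g',V'},
\]
then $(D,g,V)$ and $(D',g',V')$ are gauge equivalent in the sense of \eqref{eq:gauge}. If in addition $(M',g')=(M,g)$, then $V=V'$ on $D$.
\end{theorem}

\begin{proof}
The event in Theorem \ref{tm:lead} does not involve $g$, $\beta$, or $O$. On this event (N) holds, and hence so does Assumption \ref{as:two}. The last assertion is Theorem \ref{tm:pot}.

In general, let $\Psi$ be given by Theorem \ref{tm:conf}. Define $h>0$ by $\Psi^*g'=h^{4/(n-2)}g$, so that $h=1$ on $Z\cap D$. Put
\[
\tilde V=h^{\frac4{n-2}}V'\circ\Psi-h^{-1}\Box_gh\in C^s(D).
\]
The conformal transformation law is
\[
\big((\Box_{g'}+V')u'\big)\circ\Psi=h^{-\frac{n+2}{n-2}}(\Box_g+\tilde V)(h\,u'\circ\Psi).
\]
The diamonds are causally convex. They are therefore globally hyperbolic, and retarded solutions with sources in them restrict to retarded solutions. It follows that $V$ and $\tilde V$ have the same source-to-solution map on $Z\cap D$ in the spacetime $(D,g)$. Apply Theorem \ref{tm:pot} in this spacetime to the curves $\beta|_{[-r,r]}$ with $r<1$. Their diamonds exhaust $D$, so $V=\tilde V$ on $D$. This is \eqref{eq:gauge}.
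\end{proof}

\begin{remark}
The mean $V_0\in C^s$ is arbitrary. Hence every translate of the exceptional set is null for the law of $\rho$, which is the notion of ``almost every'' introduced in \cite{HSY92}. Replacing $\rho$ by $\epsilon\rho$ shows that uniqueness can be achieved by an arbitrarily small $C^s$ perturbation of any potential. Neither $V_0$ nor $\mu$ has to be known. In four spacetime dimensions, every integer $s\ge19$ is admissible.
\end{remark}

\section{Conclusion}\label{sec:con}

For every globally hyperbolic metric and almost every $C^s$ potential, we have shown that linear measurements near one timelike curve determine the causal diamond, the metric, and the potential up to gauge. Two observations drive the proof: (i) by band averaging, the random potential scatters at every point and in every direction, so it plays the role that the nonlinearity plays in \cite{KLU18}; and (ii) for waves that change the sign of their frequency, the residual is negligible for every $C^s$ potential, including the competing one.

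The theorem does not settle the problem for every potential. A $C^\infty$ potential violates (N), so the case $V=0$ lies outside the method. The bound $s>\frac{9n}4+9$ comes from treating the residual deterministically and is unlikely to be sharp. We have also not obtained a stability estimate. Such an estimate would require a quantitative form of (N) on a finite frequency band.

\end{document}
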